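# Treewidth and treedepth are the exact monotone Boolean exponents of subgraph isomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** The monotone *arithmetic* complexity of graph homomorphism polynomials is governed by treewidth, pathwidth, treedepth and their bounded-depth variants. We prove that the same exponents hold in the much stronger monotone *Boolean* model. For every fixed connected pattern $H$, detecting a coloured copy of $H$ requires monotone circuits of size $\Omega((n/\log n)^{\mathrm{tw}(H)+1})$ and monotone formulas of size $\Omega((n/\log n)^{\mathrm{td}(H)})$. We also determine the exponent for branching programs, and for circuits and formulas of every AND-depth. The bounds remain asymptotically tight in the exponent for bounded-degree patterns with $n^{o(1)}$ vertices. In particular, repeated squaring is optimal for monotone small-distance connectivity, including the leading constant.

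## 1. Introduction

Throughout, $H=(V,E)$ is a connected simple graph with $k\ge3$ vertices, $m$ edges and maximum degree $D$. The *host vertices* are the pairs $(v,i)\in V\times[n]$, and $v$ is the *colour* of $(v,i)$. There is one Boolean variable for each pair of host vertices whose colours are adjacent in $H$.

A *copy* is a map $\alpha\in[n]^V$, which we identify with the set $\{(v,\alpha_v):v\in V\}$. For $e\in E$, let $\alpha(e)$ be the corresponding variable. The coloured subgraph isomorphism function is
$$\mathrm{SUB}_H=\bigvee_{\alpha\in[n]^V}\ \bigwedge_{e\in E}\alpha(e).$$
Replacing $\vee,\wedge$ by $+,\times$ gives the polynomial $\mathsf{ColIso}_{H,n}$, the coloured form of the homomorphism polynomial.

### Previous results

**Arithmetic complexity.** Komarath, Pandey and Rahul [KPR] showed that the monotone circuit, branching-program and formula exponents of this polynomial are $\mathrm{tw}+1$, $\mathrm{pw}+1$ and $\mathrm{td}$. Bhargav, Chen, Curticapean and Dwivedi [BCCD] treated bounded-depth circuits. Komarath and Narayanan [KN] treated bounded-depth formulas.

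These proofs rely on the fact that a monotone arithmetic circuit can never produce a wrong monomial. A Boolean circuit can produce many, because $x\wedge x=x$ and $x\vee(x\wedge y)=x$. So these theorems give no lower bound for detecting $H$.

**Boolean complexity.** For fixed cliques, Alon and Boppana [AB], sharpening Razborov [Ra], proved the monotone bound $\Omega((n/\log n)^k)$. For general fixed patterns, the best monotone bounds I know to have been stated are the following.

- Circuits need size $n^{\Omega(\mathrm{tw}/\log \mathrm{tw})}$. This comes from the work of Li, Razborov and Rossman [LRR, Ro]; see [KR, Theorem 1.2]. Rosenthal [Ros] showed that the underlying average-case exponent can be $o(\mathrm{tw})$.
- Formulas need size $n^{\widetilde\Omega(\mathrm{td}^{1/3})}$, by Kush and Rossman [KR].

More can be extracted by applying lifting theorems [RM, GGKS, LMMPZ, dRV] to Tseitin formulas. This route gives exponents of the right order, and the sunflower versions come close to the right exponent for unrestricted circuits. For formulas, it passes through communication depth and formula balancing, which loses a constant factor in the exponent and does not preserve AND-depth.

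### The result

All circuits and formulas use AND and OR gates of unbounded fan-in. Circuit size counts wires, and formula size counts leaves. The *AND-depth* is the largest number of AND gates on a path.

A *monotone branching program* is a directed graph with a source and a sink, in which each arc is unlabelled or labelled by a variable. It accepts if some source–sink path has all its labels true. Its size is its number of arcs.

**Theorem 1.** *Let $n\ge 2$ and $\Delta\ge1$. Choose a model and its exponent $w$ from the table.*

| Monotone Boolean model | $w$ |
|---|---|
| circuits | $\mathrm{tw}(H)+1$ |
| branching programs | $\mathrm{pw}(H)+1$ |
| formulas | $\mathrm{td}(H)$ |
| circuits of AND-depth at most $\Delta$ | $\max\{2,\mathrm{ptw}_\Delta(H)+1\}$ |
| formulas of AND-depth at most $\Delta$ | $\lambda_\Delta(H)$ |

*The minimum size $S$ needed to compute $\mathrm{SUB}_H$ in that model satisfies*
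$$\left(\frac nK\right)^{w}\le S\le k^{O(1)}n^w,\qquad\text{where } K=2^{2D+9}k^6\ln n.$$

The parameters $\mathrm{ptw}_\Delta$ and $\lambda_\Delta$ are those of [BCCD] and [KN], recalled in Section 2. The upper bounds are standard, and the lower bounds are our contribution.

For fixed $H$, the two bounds differ by a factor $O(\log^w n)$. If $k=n^{o(1)}$ and $D=o(\log n)$, then $S=n^{(1\pm o(1))w}$. A monotone arithmetic computation of $\mathsf{ColIso}_{H,n}$ yields a Boolean computation of $\mathrm{SUB}_H$ with the same shape. So Theorem 1 also implies the five corresponding arithmetic characterizations, up to polylogarithmic factors.

Karchmer and Wigderson [KW] proved that repeated squaring has optimal monotone depth for connectivity up to a constant factor. For small distances we determine the constant.

**Corollary 2.** *Let $3\le k=n^{o(1)}$ and $t=\lceil\log_2(k+1)\rceil$. Consider deciding whether a layered directed graph with $k$ layers of $n$ vertices has a path from the first layer to the last. Its monotone formula size is $n^{(1\pm o(1))t}$. Its monotone depth with fan-in two is $(1\pm o(1))\,t\log_2 n$.*

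We also obtain the Boolean counterpart of the uncoloured homomorphism polynomial. The *core* of $H$ is a smallest subgraph to which $H$ has a homomorphism.

**Corollary 3.** *Fix a connected non-bipartite graph $H$. In each of the five models, deciding whether an $n$-vertex graph admits a homomorphism from $H$ has complexity between $\Omega((n/\log n)^w)$ and $O(n^w)$, where $w$ is evaluated on the core of $H$.*

For bipartite $H$, this function is just the OR of all edges.

**Scope.** The theorem concerns monotone computation only. It does not settle the corresponding questions for $\mathrm{AC}^0$ in [LRR, KR]. Some restriction on the model appears necessary: the tensor contraction algorithm in the recently announced refutation of ETH [OAI] gives time $n^{o(k)}$ for cubic patterns with $k=\Theta(\log n)$, while Theorem 1 gives $n^{\Omega(k)}$ for cubic expanders. We do not use that algorithm.

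### Idea of the proof

The negative inputs come from Tseitin's parity contradiction on $H$ [Ts], as in the lifting literature. For a fixed copy $\alpha$, we attach to every gate a set $A\subseteq E$. Roughly, $e\in A$ if the gate rejects an input that locally looks as though it contains all of $\alpha$ except $\alpha(e)$.

These sets behave like the variable sets at the gates of an arithmetic parse tree. The central estimate says that a whole *nested chain* of rejected sets, however long, has total boundary smaller than $w$, except with probability about $(K/n)^w$ over $\alpha$. One chain can describe a root–leaf path of a formula or an AND gate of large fan-in. We therefore never need to balance a formula or reduce its depth.

The cleaning step follows [GGKS]. Lemmas 6 and 7 are robust-sunflower arguments in the style of [Ro, ALWZ, LMMPZ]. Lemma 8 is a standard uncrossing argument from graph searching [BS, MN]. All are proved here.

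## 2. Graph parameters and upper bounds

A vertex is *pendant* if it has degree one. A *baggy elimination tree* [KN] is a rooted tree whose nodes are nonempty bags partitioning $V$. The ends of each edge must lie in the same bag, or in two bags of which one is an ancestor of the other.

Its *cost* is the largest total size of the bags on a root–leaf path. Its *depth* is the largest number of bags on such a path, not counting a leaf bag that consists only of pendant vertices.

The minimum cost at depth at most $\Delta$ is $\lambda_\Delta(H)$. The minimum cost with no depth restriction is the treedepth $\mathrm{td}(H)$. Thus $\lambda_\Delta\ge\mathrm{td}$, with equality when $\Delta\ge\mathrm{td}$. The treedepth of a disconnected graph is the maximum over its components. Deleting a vertex lowers treedepth by at most one.

Let $H^\circ$ be $H$ without its pendant vertices. Then $\mathrm{ptw}_\Delta(H)$ is the minimum width of a rooted tree decomposition of $H^\circ$ with at most $\Delta$ nodes on each root–leaf path.

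The upper bounds are the dynamic programs of [KPR, BCCD, KN], read over $\vee,\wedge$.

- **Formulas.** At each bag of an elimination tree, take an OR over assignments to the bag. Under it, take the AND of the newly determined edges and the child formulas. A leaf bag of pendant vertices can be split into singletons, which need no AND.
- **Circuits.** Do the same on a tree decomposition, with one subcircuit for each assignment to the intersection of a bag with its parent. Pendant vertices are handled by ORs of variables.
- **Branching programs.** Follow a path decomposition, using assignments to the current bag as states.

Each construction has size $k^{O(1)}n^w$.

We turn to the lower bounds. The function depends on all its variables, so $S\ge n^2$. This settles $w=2$. **From now on, suppose for contradiction that**
$$3\le w\le k,\qquad 1\le S<(n/K)^w. \tag{1}$$
In particular $n>K$. We may assume that circuits and formulas have no constants, unary gates or unused gates.

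For $A\subseteq E$, let $\partial A$ be the set of vertices incident both to an edge in $A$ and to an edge outside $A$. For $C\subseteq V$, let $I(C)$ be the set of edges with at least one end in $C$. We will repeatedly use the following observation:
$$H[C]\text{ connected and }C\cap\partial A=\emptyset\quad\Longrightarrow\quad I(C)\subseteq A\ \text{ or }\ I(C)\cap A=\emptyset. \tag{2}$$

## 3. Negative inputs and edge sets

Fix bits $b_v$, for $v\in V$, with odd sum. A *label* for $v$ assigns a bit to each edge at $v$, with sum $b_v$ modulo 2. Each vertex has at most $q:=2^D$ labels.

A labelling of $V$ *violates* an edge if its two ends give that edge different bits. Summing all the bits shows that every labelling violates an odd number of edges. Let $N_e$ be the set of labellings that violate exactly the edge $e$.

If $e\ne e'$ meet at $v$, flipping both their bits in the label of $v$ toggles the violation of exactly $e$ and $e'$. Since $H$ is connected, such moves can transport violations and cancel them in pairs. Hence every $N_e$ is nonempty.

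A *host labelling* $\chi$ gives each host vertex $(v,i)$ a label for $v$. Let $\mu$ be the uniform measure on host labellings. Define an input $G_\chi$ by joining $(u,i)$ to $(v,j)$ when $uv\in E$ and their labels give $uv$ the same bit. Every labelling of $V$ violates an edge, so
$$\mathrm{SUB}_H(G_\chi)=0\quad\text{for all }\chi.$$
We say that a gate *accepts $\alpha$* if it accepts the input whose only true variables are the $\alpha(e)$.

Fix a copy $\alpha$. For a set $Y$ of host labellings and $T\subseteq V$, define
$$A_T(Y)=\{e\in E:\ \exists\chi\in Y,\ \exists a\in N_e\text{ with }\chi(v,\alpha_v)=a_v\text{ for all }v\in T\},$$
$$A(Y)=\bigcap_{|T|\le2w}A_T(Y).$$
Both sets grow with $Y$, and $A_T(Y)$ shrinks as $T$ grows. Also $A(\emptyset)=\emptyset$.

We say that $U\subseteq V$ **controls** $Y$ if $|U|<w$ and $A(Y)=A_U(Y)$.

**Lemma 4.**

1. If $U$ controls $Y$, then $\partial A(Y)\subseteq U$.
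2. If $Y$ and $Y'$ are both controlled, then $A(Y\cup Y')=A(Y)\cup A(Y')$.
3. If $\alpha(e)$ is false in $G_\chi$ for every $\chi\in Y$, then $A(Y)\subseteq\{e\}$.

*Proof.* (1) Suppose that $e\in A_U(Y)$, with witnesses $\chi,a$, and that $e'$ meets $e$ at $v\notin U$. Flipping two bits of $a_v$ gives a member of $N_{e'}$ that is unchanged on $U$. So $e'\in A_U(Y)$.

(2) Let $U,U'$ be controlling sets. Then
$$A(Y\cup Y')\subseteq A_{U\cup U'}(Y\cup Y')\subseteq A_U(Y)\cup A_{U'}(Y')=A(Y)\cup A(Y').$$
The reverse inclusion is monotonicity.

(3) Take $T$ to be the two ends of $e$. A labelling in $N_{e'}$ with $e'\ne e$ does not violate $e$, so $e'\notin A_T(Y)$. ∎

## 4. Controlling entire chains

A *chain* is a sequence $Y_1\supseteq Y_2\supseteq\cdots$ of sets of host labellings. A *test* consists of at most $2w$ chains and at most two *marked* host vertices.

**Proposition 5.** *Assume (1). Let $\mathcal Y$ be a family of at most $4S$ sets of host labellings. Consider at most $3S$ tests whose chains consist of members of $\mathcal Y$. Then there are a set $\Omega$ of host labellings and a copy $\alpha$ such that:*

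1. *$A(\Omega)=E$.*
2. *For each test there is one set $U\subseteq V$ with $|U|<w$ that controls $Y\cap\Omega$ for every $Y$ in its chains, and contains the colour of every marked vertex lying in $\alpha$.*

The rest of this section proves the proposition.

### Cleaning

A *pattern* $\pi$ assigns labels to some host vertices, and $|\pi|$ is the size of its domain. Let $Y[\pi]$ be the set of members of $Y$ that extend $\pi$. Put
$$\varepsilon=(2knq)^{-6w}.$$

Start with $\Omega$ equal to the set of all host labellings. As long as there are $Y\in\mathcal Y$ and a pattern $\pi$ with $|\pi|\le3w$ such that
$$0<\mu\big((Y\cap\Omega)[\pi]\big)<\varepsilon,$$
delete $(Y\cap\Omega)[\pi]$ from $\Omega$. Each pair $(Y,\pi)$ is used at most once. The total measure deleted is therefore at most
$$4n^w(2knq)^{3w}\varepsilon<q^{-2w}.$$
So every pattern of size at most $2w$ still has an extension in $\Omega$. This proves part 1 for every $\alpha$.

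Replace each $Y\in\mathcal Y$ by $Y\cap\Omega$. We now have
$$Y[\pi]=\emptyset\quad\text{or}\quad\mu(Y[\pi])\ge\varepsilon\qquad(Y\in\mathcal Y,\ |\pi|\le3w). \tag{3}$$

### There are few minimal obstructions

Set
$$r=\lceil20w\ln(2knq)\rceil,\qquad \kappa=2wq^2r.$$

**Lemma 6.** *Let $\tau$ be a random pattern of size at most $2w$. Suppose that $\Pr[\sigma\subseteq\tau]\le\kappa^{-|\sigma|}$ for every pattern $\sigma$. Then a uniform host labelling extends some pattern in the support of $\tau$ with probability greater than $1-\varepsilon$.*

*Proof.* Let $R$ contain each host vertex independently with probability $1/q$. We first show that the probability in question is at least the probability that $R$ contains the domain of some pattern in the support.

Write the event as a disjunction over patterns. Replace the conditions "$\chi(z)=\ell$" by "$z\in R$", one host vertex $z$ at a time, conditioning on all the randomness at the other vertices. Unless the event is then already decided, its probability is at least $1/q$ before the replacement and exactly $1/q$ afterwards. This proves the comparison.

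Let $\nu$ be the distribution of the domain of $\tau$. For every set $J$ of host vertices,
$$\Pr_{B\sim\nu}[J\subseteq B]\le(q/\kappa)^{|J|}.$$
Let $R'$ contain each host vertex independently with probability $p=1/(qr)$, and put
$$X=\sum_B\nu(B)\,p^{-|B|}\,\mathbf 1[B\subseteq R'].$$
Then $\mathbb EX=1$. For independent $B,B'\sim\nu$,
$$\mathbb EX^2=\mathbb E\,p^{-|B\cap B'|}\le\mathbb E_B\sum_{J\subseteq B}\left(\frac q{p\kappa}\right)^{|J|}\le\left(1+\frac1{2w}\right)^{2w}<3.$$
By Cauchy–Schwarz, $\Pr[X>0]>1/3$. The set $R$ can be coupled to contain $r$ independent copies of $R'$. So the failure probability is at most $(2/3)^r\le\exp(-r/3)<\varepsilon$. ∎

Let $Y\in\mathcal Y$, $|\pi|<w$ and $Y[\pi]\ne\emptyset$. An *obstruction* for $(Y,\pi)$ is an inclusion-minimal pattern $\rho$, with domain disjoint from that of $\pi$, such that $Y[\pi\cup\rho]=\emptyset$. Every obstruction is nonempty.

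**Lemma 7.** *For $1\le i\le2w$, the pair $(Y,\pi)$ has at most $\kappa^i$ obstructions of size $i$.*

*Proof.* Suppose there are more. Choose an inclusion-maximal pattern $\sigma$ contained in more than $\kappa^{i-|\sigma|}$ of them; the empty pattern qualifies. Necessarily $|\sigma|<i$. By the minimality of obstructions, $Y[\pi\cup\sigma]\neq\emptyset$. By (3), this set has measure at least $\varepsilon$.

Choose a uniformly random obstruction $\rho\supseteq\sigma$ of size $i$, and put $\tau=\rho\setminus\sigma$. By the maximality of $\sigma$, this random pattern satisfies the hypothesis of Lemma 6. No member of $Y[\pi\cup\sigma]$ extends any value of $\tau$. So this set has measure less than $\varepsilon$, a contradiction. ∎

### Choosing the copy

Fix a test. Let $\beta$ be a set of fewer than $w$ host vertices with distinct colours, and let $U$ be its set of colours. For copies $\alpha\supseteq\beta$, the sets $A_U(Y)$ depend only on $\beta$.

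For each chain of the test and each $e\in E$, take the **last** member $Y'$ of the chain with $e\in A_U(Y')$, if there is one. Fix a witnessing labelling $a\in N_e$, and let $\pi$ be the pattern it induces on $\beta$. Thus $Y'[\pi]\ne\emptyset$. All these choices are made as functions of $\beta$ alone.

The *extensions* of $\beta$ are:

- the domains of the obstructions of size at most $2w$ for these pairs $(Y',\pi)$;
- the singletons consisting of a marked vertex outside $\beta$.

By Lemma 7, the number of extensions of size $i$ is at most
$$2wm\kappa^i+2\le L^i,\qquad\text{where } L:=3wm\kappa.$$

Given $\alpha$, start with $\beta=\emptyset$. While $|\beta|<w$ and $\alpha$ contains an extension of $\beta$, add such an extension to $\beta$. The test *fails* if the process reaches $|\beta|\ge w$.

**A test that does not fail satisfies part 2.** Let $U$ be the set of colours of the final $\beta$. Every marked vertex in $\alpha$ lies in $\beta$.

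Let $Y$ be a member of a chain, and let $e\in A_U(Y)$. Take the $Y',a,\pi$ chosen for this chain and this edge. Then $Y'\subseteq Y$. For any $T$ with $|T|\le2w$, let $\rho$ be the pattern that $a$ induces on the vertices of $\alpha$ with colours in $T\setminus U$.

If $Y'[\pi\cup\rho]$ were empty, then $\rho$ would contain an obstruction. Its domain would be an extension contained in $\alpha$, and the process would not have stopped. Hence $e\in A_T(Y')\subseteq A_T(Y)$. Since $T$ was arbitrary, $A_U(Y)=A(Y)$.

**Some copy fails no test.** We have $w\le k\le n$, $D<k$ and $m\le k^2/2$. These give $r\le42k^2\ln n$ and
$$4L\le504\cdot4^Dk^6\ln n\le K<n.$$

Choose $\alpha$ uniformly at random. For a fixed test, there are at most $2^{t-1}L^t$ sequences of successive extensions with total size $t$, since $t$ has $2^{t-1}$ compositions. Each such sequence lies in $\alpha$ with probability at most $n^{-t}$. So the test fails with probability at most
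$$\sum_{t\ge w}2^{t-1}(L/n)^t\le(2L/n)^w\le2^{-w}(K/n)^w.$$
By (1), the probability that some test fails is less than $3\cdot2^{-w}<1$. This proves Proposition 5. ∎

In the applications below, we define the sets and tests first and then apply Proposition 5. After that, all sets are understood to be intersected with $\Omega$, which preserves inclusions and unions. For a gate or variable $g$, write
$$R_g=\{\chi:g(G_\chi)=0\}.$$

## 5. Formulas: treedepth

Let $w=\mathrm{td}(H)$, and suppose that a formula satisfies (1). Make all its gates binary; this does not change its size.

For each gate $g$, let $Y_g$ be the intersection of $R_h$ over all gates $h$ on the path from the output to $g$, including $g$. At an OR gate, both children have the same set as the gate. At an AND gate with children $g_1,g_2$, we have $Y_g=Y_{g_1}\cup Y_{g_2}$.

Use one test for each leaf. Its chain consists of the sets $Y_g$ along the path to that leaf. Its marked vertices are the two ends of the leaf's variable. Apply Proposition 5, and put
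$$A_g=A(Y_g),\qquad W_g=\bigcup_{h\text{ on the path from the output to }g}\partial A_h.$$
By Lemma 4 and Proposition 5:

- at the output, $A_g=E$ and $W_g=\emptyset$;
- at an AND gate, $A_g=A_{g_1}\cup A_{g_2}$;
- at every gate, $|W_g|<w$;
- at a leaf reading $\alpha(e)$, we have $A_g\subseteq\{e\}$ and $|W_g\cup e|<w$, viewing $e$ as a set of two vertices.

We walk down the formula. We maintain a gate $g$ accepting $\alpha$ and a nonempty connected set $C\subseteq V$ such that
$$C\cap W_g=\emptyset,\qquad I(C)\subseteq A_g,\qquad\mathrm{td}(H[C])\ge w-|W_g|. \tag{4}$$
Start at the output with $C=V$. At an OR gate, move to a child that accepts $\alpha$. Nothing in (4) changes.

At an AND gate, both children accept $\alpha$. Order them so that $|W_{g_1}|\le|W_{g_2}|$. Let $C'$ be a component of $H[C]-W_{g_1}$ with maximum treedepth. At most $|W_{g_1}|-|W_g|$ vertices were deleted from $C$, so such a component exists and
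$$\mathrm{td}(H[C'])\ge w-|W_{g_1}|\ge1.$$
By (2), there are two cases.

- If $I(C')\subseteq A_{g_1}$, move to $(g_1,C')$.
- Otherwise $I(C')\subseteq A_g\setminus A_{g_1}\subseteq A_{g_2}$. Then $C'$ avoids $\partial A_{g_2}$, and hence avoids $W_{g_2}$. Also $\mathrm{td}(H[C'])\ge w-|W_{g_2}|$. Move to $(g_2,C')$.

In both cases (4) is preserved.

The walk ends at a leaf $g$ reading some $\alpha(e)$, with $I(C)\subseteq\{e\}$. Since $H$ is connected and has at least two edges, $C$ is a single pendant end of $e$. By (4), this vertex lies outside $W_g$, and $|W_g|\ge w-1$. Thus $|W_g\cup e|\ge w$, a contradiction. ∎

## 6. Circuits and branching programs

### An uncrossing lemma

A *splitting* on a tree $\mathcal T$ assigns to each node $t$ a partition of $E$. The partition has an *own part* $O_t$ and one part $F_{t,s}$ for each neighbour $s$. Parts may be empty. For adjacent nodes we require
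$$F_{t,s}\cap F_{s,t}=\emptyset.$$
The tree edge $ts$ is *exact* if also $F_{t,s}\cup F_{s,t}=E$. The *bag* $B_t$ consists of the ends of the edges in $O_t$, together with all vertices incident to edges in two different parts at $t$.

**Lemma 8.** *Every splitting can be replaced by one on the same tree in which all tree edges are exact, no bag has larger size, and each own part is contained in the original own part. The new bags form a tree decomposition of $H$, and each edge of $H$ lies in exactly one own part.*

*Proof.* To *grow $t$ toward $s$*, replace $F_{t,s}$ by its superset $F'=E\setminus F_{s,t}$, and remove $F'$ from the other parts at $t$. The result is a splitting in which $ts$ is exact.

A vertex of the new bag that is incident to $F'$ lies in $\partial F'=\partial F_{s,t}$. Every other vertex of the new bag lies in $B_t\setminus\partial F_{t,s}$. Since $\partial F_{t,s}\subseteq B_t$, the new bag has size at most
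$$|B_t|-|\partial F_{t,s}|+|\partial F_{s,t}|. \tag{5}$$

Among the splittings that obey the stated restrictions on bag sizes and own parts, minimize $\sum_t|B_t|$. By (5), applied in both directions, every minimizer has $|\partial F_{t,s}|=|\partial F_{s,t}|$ on every tree edge. So growing takes minimizers to minimizers.

Root the tree. From the top down, grow each non-root node toward its parent. Once an edge is made exact in this way, the partitions at its ends never change again. Thus all edges become exact.

Now fix $e\in E$. Orient the tree edge $ts$ toward $s$ when $e\in F_{t,s}$. By exactness, every tree edge gets exactly one direction. Every node has outdegree at most one, and has outdegree zero exactly when it owns $e$. So $e$ has a unique owner, and all tree edges point toward it.

It follows that $v\in B_t$ exactly when $t$ lies in the minimal subtree containing the owners of the edges at $v$. This is a tree decomposition. ∎

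### Circuits

Suppose that a circuit satisfies (1). For an AND gate $g$ with children $g_1,\dots,g_f$, use the test consisting of the chain
$$Y_{g,j}=R_{g_j}\cup\dots\cup R_{g_f}\qquad(1\le j\le f). \tag{6}$$
Its first member is $R_g$. For every other gate, use the one-element chain $R_g$. There are at most $3S$ sets and $2S$ tests.

Apply Proposition 5. For an AND gate $g$, put
$$A_{g,j}=A(Y_{g,j}),\qquad A_{g,f+1}=\emptyset,\qquad Z_g=\bigcup_j\partial A_{g,j}.$$
By Lemma 4(1), $|Z_g|<w$.

For each gate $h$ accepting $\alpha$, follow accepting children through OR gates until reaching an AND gate or an input. Call it $h^*$. Then $R_h\subseteq R_{h^*}$.

If an AND gate $g$ accepts $\alpha$, the sets $X_{g,j}=A_{g,j}\setminus A_{g,j+1}$ partition $A(R_g)$. Lemma 4(2) gives
$$X_{g,j}\subseteq A(R_{g_j})\subseteq A(R_{g_j^*}). \tag{7}$$

Unfold the circuit into a tree. Its root is $o^*$, where $o$ is the output, and the children of an AND node $g$ are $g_1^*,\dots,g_f^*$. Define a splitting as follows.

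- At each non-root node $g$, the part toward the parent is $E\setminus A(R_g)$. At the root, $A(R_g)=E$.
- At an AND node, the part toward child $j$ is $X_{g,j}$, and the own part is empty.
- At an input reading $\alpha(e)$, the own part is $A(R_g)\subseteq\{e\}$.

The disjointness requirement is (7). The bag of an AND node lies in $Z_g$. The bag of an input has at most $2\le w-1$ vertices. So Lemma 8 gives a tree decomposition of $H$ with all bags of size at most $w-1$. For $w=\mathrm{tw}(H)+1$, this is a contradiction.

Suppose now that the AND-depth is at most $\Delta$. After applying Lemma 8, each edge $e$ is owned by an input leaf that owns nothing else. By exactness, the part of that leaf's parent toward it is $\{e\}$. So every non-pendant end of $e$ belongs to the parent's bag.

Delete all input leaves from the tree, and all pendant vertices from the bags. What remains is a tree decomposition of $H^\circ$, with at most $\Delta$ nodes on each root–leaf path and bags of size at most $w-1$. For $w=\mathrm{ptw}_\Delta(H)+1$, this is a contradiction. ∎

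### Branching programs

Let $w=\mathrm{pw}(H)+1$, and suppose that a branching program without isolated nodes satisfies (1). For a node $p$, let $R_p$ be the set of $\chi$ for which $p$ is unreachable from the source on input $G_\chi$. An arc $p\to p'$ with label $x$ gives
$$R_{p'}\subseteq R_p\cup R_x,$$
where $R_x=\emptyset$ for an unlabelled arc.

For each arc, use a test with the three one-element chains $R_p,R_{p'},R_x$, and mark the ends of $x$. Apply Proposition 5.

Choose a path $p_0,\dots,p_\ell$ that accepts $\alpha$, and put $A_i=A(R_{p_i})$. Then $A_0=\emptyset$ and $A_\ell=E$. By Lemma 4, $A_i\setminus A_{i-1}$ is contained in $\{e\}$ if arc $i$ reads $\alpha(e)$, and is empty if that arc is unlabelled.

Define a splitting on the path with nodes $1,\dots,\ell$. Node $i$ has:

- the part $A_i\cap A_{i-1}$ toward $i-1$;
- the own part $A_i\setminus A_{i-1}$;
- the part $E\setminus A_i$ toward $i+1$.

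The two parts that would point beyond the ends of the path are empty. The bag at $i$ lies in the union of $\partial A_{i-1}$, $\partial A_i$ and the ends of the edge read by arc $i$. By that arc's test, it has size at most $w-1$. Lemma 8 gives a path decomposition of width at most $w-2$, a contradiction. ∎

## 7. Bounded-depth formulas

Let $w=\lambda_\Delta(H)$. If $\Delta\ge\mathrm{td}(H)$, then $w=\mathrm{td}(H)$ and Section 5 applies. We may therefore assume that $\Delta<w$.

Suppose that a formula of AND-depth at most $\Delta$ satisfies (1). Use the sets and tests from the circuit proof, and add one test for each leaf. This test contains the chains (6) of all AND ancestors of the leaf, and marks the ends of its variable. The formula has fewer than $2S$ gates and fewer than $2S$ wires. So there are at most $4S$ sets and $3S$ tests.

Apply Proposition 5. Inclusion (7) holds as before. In addition, every leaf reading a variable $\alpha(e)$ satisfies
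$$\Big|\,e\cup\bigcup_{g\text{ an AND ancestor of the leaf}}Z_g\,\Big|<w. \tag{8}$$

We build a baggy elimination tree recursively. The recursion receives an AND gate or input $g$ that accepts $\alpha$, together with a nonempty connected set $C$ such that $I(C)\subseteq A(R_g)$. It starts at $(o^*,V)$.

**Input gates.** If $g$ reads $\alpha(e)$, then $I(C)\subseteq\{e\}$. So $C$ is a single pendant end of $e$. Return the leaf bag $C$.

**AND gates.** Put $B=C\cap Z_g$. Each component $C'$ of $H[C]-B$ avoids every $\partial A_{g,j}$. By (2), $I(C')$ lies in a single part $X_{g,j}$. By (7), we may recurse on $(g_j^*,C')$.

If $B\ne\emptyset$, return the root bag $B$ with the resulting trees below it. If $B=\emptyset$, there is just one component, and we return its tree.

Every vertex enters exactly one bag, and no edge joins two different components at a recursive step. So the result is a baggy elimination tree for $H$.

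Along any root–leaf path, the bags come from distinct gates on one path of the formula. Each bag coming from an AND gate $g$ lies in $Z_g$. The only other possible bag is a final pendant singleton, which is not counted in the depth. Thus the depth is at most $\Delta$.

If the path in the formula ends at an AND gate, extend it to a leaf accepting $\alpha$. By (8), the cost of the tree is less than $w=\lambda_\Delta(H)$. This contradiction completes the proof of Theorem 1. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* The problem is $\mathrm{SUB}_{P_k}$, where $P_k$ is the path on $k$ vertices. We have $\mathrm{td}(P_k)=t$ and $K=n^{o(1)}$, so Theorem 1 gives the formula size.

A circuit of fan-in two and depth $d$ unfolds into a formula with at most $2^d$ leaves. This gives the lower bound on depth. Recursively guessing the vertex in the middle layer gives depth $t(\log_2n+O(1))$. ∎

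*Proof of Corollary 3.* A graph admits a homomorphism from $H$ exactly when it admits one from the core of $H$. So assume that $H$ is a core. It is connected and has at least three vertices.

For the upper bound, take $\mathrm{SUB}_H$ and replace the variable joining $(u,i)$ to $(v,j)$ by the input edge $ij$, or by $0$ if $i=j$.

For the lower bound, take $k$ classes of $\lfloor n/k\rfloor$ input vertices, indexed by $V$. Allow edges only between classes that are adjacent in $H$. A homomorphism from $H$ into such a graph, followed by the projection to the classes, is an endomorphism of $H$. Since $H$ is a core, it is an automorphism. Precomposing with its inverse gives a correctly coloured copy of $H$. The restricted function is therefore $\mathrm{SUB}_H$, and Theorem 1 applies. ∎

## References

- **[AB]** N. Alon, R. Boppana. The monotone circuit complexity of Boolean functions. *Combinatorica*, 1987.
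- **[ALWZ]** R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. *Annals of Mathematics*, 2021.
- **[BCCD]** C. S. Bhargav, S. Chen, R. Curticapean, P. Dwivedi. Monotone bounded-depth complexity of homomorphism polynomials. arXiv:2505.22894.
- **[BS]** D. Bienstock, P. Seymour. Monotonicity in graph searching. *Journal of Algorithms*, 1991.
- **[dRV]** S. F. de Rezende, M. Vinyals. Lifting with colourful sunflowers. CCC 2025.
- **[GGKS]** A. Garg, M. Göös, P. Kamath, D. Sokolov. Monotone circuit lower bounds from resolution. STOC 2018.
- **[KN]** B. Komarath, R. Narayanan. Monotone bounded depth formula complexity of graph homomorphism polynomials. MFCS 2026; arXiv:2511.03388.
- **[KPR]** B. Komarath, A. Pandey, C. S. Rahul. Monotone arithmetic complexity of graph homomorphism polynomials. *Algorithmica*, 2023; arXiv:2011.04778.
- **[KR]** D. Kush, B. Rossman. Tree-depth and the formula complexity of subgraph isomorphism. FOCS 2020; arXiv:2004.13302.
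- **[KW]** M. Karchmer, A. Wigderson. Monotone circuits for connectivity require super-logarithmic depth. *SIAM Journal on Discrete Mathematics*, 1990.
- **[LMMPZ]** S. Lovett, R. Meka, I. Mertz, T. Pitassi, J. Zhang. Lifting with sunflowers. ITCS 2022.
- **[LRR]** Y. Li, A. Razborov, B. Rossman. On the $\mathrm{AC}^0$ complexity of subgraph isomorphism. *SIAM Journal on Computing*, 2017.
- **[MN]** F. Mazoit, N. Nisse. Monotonicity of non-deterministic graph searching. *Theoretical Computer Science*, 2008.
- **[OAI]** OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026, Theorem D.1; restated in arXiv:2611.11832.
- **[Ra]** A. Razborov. Lower bounds on the monotone complexity of some Boolean functions. *Doklady Akademii Nauk SSSR*, 1985.
- **[RM]** R. Raz, P. McKenzie. Separation of the monotone NC hierarchy. *Combinatorica*, 1999.
- **[Ro]** B. Rossman. The monotone complexity of $k$-clique on random graphs. *SIAM Journal on Computing*, 2014.
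- **[Ros]** G. Rosenthal. Beating treewidth for average-case subgraph isomorphism. *Algorithmica*, 2021.
- **[Ts]** G. S. Tseitin. On the complexity of derivation in propositional calculus. 1968.
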